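\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint,enumitem,hyperref}
\let\pa\partial
\let\e\varepsilon
\newcommand{\BR}{\mathbb R}
\newcommand{\BS}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]

\begin{document}

\title[Minimal cones at infinity]{On the minimal cone at infinity of a minimizing solution to a vector-valued Allen-Cahn system}
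\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study bounded minimizers of an Allen-Cahn system with any finite number of nondegenerate wells whose surface tensions satisfy the strict triangle inequalities. In every dimension we prove a monotonicity formula with the scaling of area, up to an error that decays like a power of the radius. Consequently all blow-downs are minimizing cones. In dimensions two and three, every entire minimizer converges at infinity to a single cone. The converse fails: we construct two four-well potentials with the same surface tensions, and a minimizing cross which is the blow-down of an entire minimizer for the first potential but not for the second.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The link between the scalar Allen-Cahn equation and minimal surfaces rests on Modica's inequality $\frac12|\nabla u|^2\le W(u)$ \cite{Modica}. It implies that the energy of an entire solution in $B_R$, divided by $R^{n-1}$, increases with $R$. An entire minimizer therefore looks like an area-minimizing cone at large scales, and by Savin's theorem \cite{Savin} it is one-dimensional when this cone is flat.

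For the system
\begin{equation}\label{system}
\Delta u-W_u(u)=0,\qquad u:\BR^n\to\BR^m,\qquad \{W=0\}=\cA:=\{a_1,\dots,a_N\},
\end{equation}
with energy
\[
J(u;\Omega)=\int_\Omega e(u)\,dx,\qquad e(u)=\tfrac12|\nabla u|^2+W(u),
\]
minimal surfaces are replaced by weighted minimal partitions \cite{Baldo}. Their singular cones describe junctions of three or more phases. One expects a correspondence between these cones and the entire minimizers of \eqref{system}; see the discussion by Alikakos, Fusco and Geng \cite{AFG}. It has two halves.
\begin{enumerate}[label=(Q\arabic*),leftmargin=3em]
\item Is every entire minimizer asymptotic to a minimizing cone?
\item Is every minimizing cone the blow-down of an entire minimizer?
\end{enumerate}

The obstacle to (Q1) is that Modica's inequality fails for systems \cite{Smy}. The monotone quantity available for all solutions is $R^{2-n}J(u;B_R)$ \cite{Ali}, which has the wrong scaling. Bethuel \cite{Bethuel} found a substitute for the limiting measures in the plane, and Laux and Takasao \cite{LT} treat a particular parabolic system. For planar minimizers with three wells, Sandier and Sternberg \cite{SS} proved an asymptotic monotonicity formula and deduced that blow-downs are cones. Geng then proved that a triple-junction blow-down is unique \cite{G1}. He also showed that the diffuse interface stays at bounded distance from it when the heteroclinic connections are unique and nondegenerate \cite{G2}. These arguments are two-dimensional. For $n\ge3$ and general multi-well potentials, to our knowledge it was not known whether $R^{1-n}J(u;B_R)$ has a limit, or whether blow-downs are cones.

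For (Q2), equivariant junction solutions were constructed in \cite{BGS,GS}; see also \cite{AFS}. Minimizing triple junctions without symmetry were obtained in \cite{AG,SS}. In \cite{AFG}, four-junction minimizers are constructed for the tensions
\begin{equation}\label{tensions}
\sigma_{12}=\sigma_{23}=\sigma_{34}=\sigma_{41}=1,\qquad \sigma_{13}=\sigma_{24}=s\in(\sqrt2,2).
\end{equation}
The lines $\BR(\cos\phi,\pm\sin\phi)$ cut the plane into sectors $D_1,\dots,D_4$, numbered counterclockwise from the one containing $(1,0)$. The \emph{cross} $E_\phi=\sum a_i\mathbf 1_{D_i}$ is minimizing if $\max\{\sin\phi,\cos\phi\}\le s/2$. By \cite[Theorem 1.1]{AFG} it is a blow-down if this inequality is strict. The case of equality is left open in \cite[Remark 1.1]{AFG}.

We prove the monotonicity formula for minimizers in all dimensions, answer (Q1) affirmatively for $n\le3$, and show that the answer to (Q2) is no. The hypotheses are the following.
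\begin{enumerate}[label=\textup{(W\arabic*)},leftmargin=3em]
\item $W\in C^2(\BR^m;[0,\infty))$ has $N\ge2$ zeros $a_1,\dots,a_N$, each $D^2W(a_i)$ is positive definite, and $v\cdot DW(v)>0$ for $|v|\ge M$.
\item The tensions $\sigma_{ij}=d_W(a_i,a_j)$, with $d_W$ as in \eqref{dW}, satisfy $\sigma_{ij}<\sigma_{ik}+\sigma_{kj}$ for distinct $i,j,k$.
\end{enumerate}
We assume no symmetry, and no uniqueness or nondegeneracy of the heteroclinics. A \emph{minimizer in $\Omega$} is a map $u\in H^1_{\rm loc}(\Omega;\BR^m)$ with $|u|\le M$ such that $J(u;A)\le J(v;A)$ whenever $A\Subset\Omega$ is open and $v-u\in H^1_0(A)$. Since $M$ may be increased, this covers every bounded minimizer. A \emph{partition} is a map $E\in BV_{\rm loc}(\Omega;\cA)$. We set
\[
E_i=\{E=a_i\},\qquad \mu_E(A)=\sum_{i<j}\sigma_{ij}\cH^{n-1}(\pa^*E_i\cap\pa^*E_j\cap A),\qquad \pa E=\operatorname{spt}\mu_E .
\]
A \emph{minimizing cone} is a $0$-homogeneous partition of $\BR^n$ that minimizes this weighted perimeter under compact perturbations. Write $A_{r,R}=B_R\setminus\overline{B_r}$ and
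\[
\Theta(R)=R^{1-n}J(u;B_R).
\]

\begin{theorem}[Monotonicity formula]\label{thm:mono}
Assume \textup{(W1)}, \textup{(W2)} and $n\ge2$. There are $\alpha,C>0$, depending only on $n,W,M$, such that every minimizer $u$ in $B_{8R}$, $R\ge1$, satisfies
\begin{equation}\label{equip}
\int_{B_R}\Big|\tfrac12|\nabla u|^2-W(u)\Big|\,dx\le CR^{n-1-\alpha}
\end{equation}
and
\begin{equation}\label{mono}
\Big|\Theta(R)-\Theta(r)-\int_{A_{r,R}}\frac{|\pa_ru|^2}{|x|^{n-1}}\,dx\Big|\le Cr^{-\alpha}\qquad\text{for }1\le r\le R.
\end{equation}
If $u$ is an entire minimizer, then $\Theta_\infty=\lim_{R\to\infty}\Theta(R)$ exists. Moreover, every sequence $R_k\to\infty$ has a subsequence along which $u(R_k\,\cdot)$ converges in $L^1_{\rm loc}$ to a minimizing cone $E$ with $\mu_E(B_1)=\Theta_\infty$.
\end{theorem}

For minimizers of $\int\frac\e2|\nabla u|^2+\frac1\e W(u)$, the error in \eqref{mono} becomes $C(\e/r)^\alpha$. Minimality cannot be dropped, since the solutions of Bethuel, Liu and Oliver-Bonafoux \cite{BLO} violate \eqref{equip}.

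\begin{theorem}[The cone at infinity]\label{thm:unique}
Assume \textup{(W1)}, \textup{(W2)} and $n\in\{2,3\}$. For every entire minimizer $u$ there are a minimizing cone $E$ and constants $C,\gamma_0>0$ such that
\begin{equation}\label{rate}
\int_{B_1}|u(Rx)-E(x)|\,dx\le C(\log R)^{-\gamma_0}\qquad\text{for all }R\ge2.
\end{equation}
The density $\Theta_\infty$ lies in a finite set determined by $n$ and $(\sigma_{ij})$. If $n=2$ and $u$ is not constant, then $\pa E$ is a finite union of rays and, for some $c>0$,
\begin{equation}\label{planar}
|u(z)-E(z)|+|\nabla u(z)|\le Ce^{-c\dist(z,\pa E)}.
\end{equation}
\end{theorem}

For example, if $n=3$ and all tensions are equal, Taylor's classification \cite{Taylor} applies to $\pa E$. Every nonconstant entire minimizer is then asymptotic to one fixed plane, triod times a line, or tetrahedral cone.

\begin{theorem}[The borderline cross]\label{thm:cross}
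Let $s\in(\sqrt2,2)$ and $\cos\phi=s/2$, $0<\phi<\pi/4$. There are four-well potentials $W^+,W^-\in C^\infty(\BR^2)$, both satisfying \textup{(W1)} and \eqref{tensions}, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item for $W^+$, the minimizing cone $E_\phi$ is the blow-down of an entire minimizer;
\item for $W^-$, no entire minimizer has $E_\phi$ as a blow-down along any sequence.
\end{enumerate}
\end{theorem}

\begin{rmk}
Both potentials satisfy the hypotheses of \cite{AFG}. Hence the strict inequality in their theorem cannot be relaxed, and no condition on the cone and the tensions alone decides the borderline case. Part (ii) also excludes, for $W^-$, the minimizers with two separated triple-junction cores considered in \cite[Remark 1.1]{AFG}. We make no claim about uniqueness of the blow-down for $n\ge4$.
\end{rmk}

\medskip
\noindent\textbf{Main ideas of the proof.}
As in \cite{SS}, \eqref{mono} follows from \eqref{equip} and the Pohozaev identity. For \eqref{equip} we need both inequalities of $\Gamma$-convergence with a power error, without knowing what the junctions look like. Where only two phases are present, the coarea formula converts $u$ into a partition with essentially no loss. We show that the part of the interface which sees three phases is porous, so it is smaller by a power of the scale. In the other direction, any competing partition is first replaced by the minimizer of a penalized perimeter. The irregular part of this minimizer is again porous, and heteroclinics can be inserted along the rest. Porosity is used in a similar way for the Mumford-Shah functional in \cite{DF}.

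These two estimates reduce Theorem \ref{thm:unique} to an epiperimetric inequality for partitions of $\BR^3$. Such inequalities are known for two-dimensional soap films and currents \cite{Taylor,White,David}. With general weights the cones are not classified, and a vertex of the link may split into several vertices at no cost. We prove a logarithmic inequality of the type introduced for smooth cones by Engelstein, Spolaor and Velichkov \cite{EnSV}, in the two-sided form of Edelen, Spolaor and Velichkov \cite{EdSV}. We reduce an arbitrary trace to one cut out by a bounded number of great circles. The length of such a trace is a discontinuous but subanalytic function of the circles. After uniformization of its graph, the classical \L ojasiewicz inequality applies. The estimate \eqref{planar} uses the Airy potential of the stress tensor, which appears for the scalar equation in \cite{Wang}.

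For Theorem \ref{thm:cross}(ii) we write the energy density as a null Lagrangian plus a nonnegative defect. Geng \cite{G3} used such an identity to characterize the explicit equilateral junction of \cite{KS}. We find an isosceles family of junctions with this structure and reflect the potential across one side. Two distant triple junctions then have arbitrarily small defect. A minimizer asymptotic to the cross must therefore solve a first-order system, and this system has no solution with four phases.

Section \ref{sec:prelim} collects known facts. Section \ref{sec:balls} contains the energy comparisons and the proof of Theorem \ref{thm:mono}. The epiperimetric inequality is proved in Section \ref{sec:epi}. Theorems \ref{thm:unique} and \ref{thm:cross} are proved in Sections \ref{sec:unique} and \ref{sec:cross}.

\section{Preliminaries}\label{sec:prelim}

In Sections \ref{sec:prelim}--\ref{sec:epi}, the constants $c,C>0$ depend only on $n,W,M$ unless stated otherwise. We write $N_r(S)$ for the open $r$-neighborhood of a set $S$.

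\subsection{The metric $d_W$ and basic estimates}
Let
\begin{equation}\label{dW}
d_W(v,v')=\inf\int_0^1\sqrt{2W(\gamma)}\,|\gamma'|\,dt,
\end{equation}
the infimum being over Lipschitz paths from $v$ to $v'$. We call the integral the \emph{$W$-length} of $\gamma$. For Lipschitz $u$,
\[
|\nabla d_W(a_i,u)|\le\sqrt{2W(u)}\,|\nabla u|\le e(u).
\]
On bounded sets, $W$ is comparable to $\dist(\cdot,\cA)^2$ and $d_W(a_i,\cdot)$ is comparable to $|\cdot-a_i|^2$.

Under (W1) and (W2), each $\sigma_{ij}$ is the energy of a heteroclinic connection, which converges exponentially at both ends \cite{ZS,MS,AFS}. Cutting it off, we get for each $T\ge1$ a path $U^T_{ij}$ with
\begin{equation}\label{profile}
\begin{gathered}
U^T_{ij}=a_i\ \text{ on }(-\infty,-T],\qquad U^T_{ij}=a_j\ \text{ on }[T,\infty),\qquad U^T_{ji}(t)=U^T_{ij}(-t),\\
\|U^T_{ij}\|_{C^2}\le C,\qquad J(U^T_{ij};\BR)\le\sigma_{ij}+Ce^{-cT}.
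\end{gathered}
\end{equation}

Fix $\delta>0$ so small that the balls $B_{4\delta}(a_i)$ are disjoint and $W$ is uniformly convex on them. The \emph{diffuse interface} of $u$ is
\[
Z=\{x:\dist(u(x),\cA)\ge\delta\}.
\]
If $u$ is a minimizer in $B_{r+1}(x)$ and $r\ge1$, then (see \cite[Chapter 5]{AFS})
\begin{gather}
|\nabla u|\le C\ \text{ in }B_r(x),\qquad J(u;B_r(x))\le Cr^{n-1},\label{basic}\\
\dist(u(x),\cA)+|\nabla u(x)|\le Ce^{-cr}\qquad\text{if }B_r(x)\cap Z=\emptyset.\label{decay}
\end{gather}

\subsection{Almost minimizing partitions}
A partition $E$ is a \emph{$\Lambda$-minimizer} in $\Omega$ if
\[
\mu_E(A)\le\mu_F(A)+\Lambda|\{E\ne F\}|\qquad\text{whenever }\{E\ne F\}\Subset A\Subset\Omega,\ A\text{ open}.
\]
It is \emph{minimizing} if $\Lambda=0$. A point $x\in\pa E$ is \emph{$r$-regular} if in $B_r(x)$ the map $E$ takes two values, on the two sides of a $C^1$ graph $\{x_n=g(x')\}$ with $|\nabla g(x')|\le(|x'|/r)^{1/4}$. Here the coordinates are orthonormal and centered at $x$. A point is \emph{regular} if it is $r$-regular for some $r>0$.

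\begin{lemma}\label{lem:sharp}
There is $\eta_0>0$ with the following properties. Let $E$ be a $\Lambda$-minimizer in $\Omega$, and let $B_r(x)\subset\Omega$ with $\Lambda r\le\eta_0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $|B_r(x)\setminus(E_i\cup E_j)|\le\eta_0r^n$, then $E\in\{a_i,a_j\}$ a.e.\ in $B_{r/2}(x)$.
\item If $x\in\pa E$, then $cr^{n-1}\le\mu_E(B_r(x))\le Cr^{n-1}$. Moreover, $\mu_E$-almost every point is regular.
\item The ratio $\vartheta_E(x,r)=e^{C\Lambda r}r^{1-n}\mu_E(B_r(x))$ is nondecreasing in $r$. If $\Lambda=0$ and the ratio is constant on an interval, then $E$ is $0$-homogeneous about $x$ in the corresponding annulus.
\item If $E^k$ are $\Lambda_k$-minimizers in $\Omega$ and $\Lambda_k\to\Lambda$, a subsequence converges in $L^1_{\rm loc}$ to a $\Lambda$-minimizer $E^\infty$, and $\mu_{E^k}\rightharpoonup\mu_{E^\infty}$. If $y$ is regular for $E^\infty$, there is $\rho>0$ such that, for large $k$, all points of $\pa E^k\cap B_\rho(y)$ are $\rho$-regular for $E^k$.
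\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is Leonardi's infiltration lemma \cite{Leo}. We include the argument to cover $\Lambda>0$. Put $f(a_k)=\frac12(\sigma_{ik}-\sigma_{jk}+\sigma_{ij})$. Then $f(a_i)=0$ and $f(a_j)=\sigma_{ij}$. By (W2), $|f(a_k)-f(a_l)|<\sigma_{kl}$ for every other pair $k\ne l$. Let $V$ be the complement of $E_i\cup E_j$ and let $\omega(\rho)=|V\cap B_\rho(x)|$. By the coarea formula, some $t\in(0,\sigma_{ij})$ satisfies
\[
\sigma_{ij}\Per(\{f(E)>t\};B_\rho(x))\le\mu_E(B_\rho(x))-c\Per(V;B_\rho(x)).
\]
In $B_\rho(x)$, replace $E$ by $a_j$ on $\{f(E)>t\}$ and by $a_i$ elsewhere. This changes $E$ only on $V$, so $c\Per(V;B_\rho(x))\le C\omega'+\Lambda\omega$ for a.e.\ $\rho$. For small $\eta_0$, the isoperimetric inequality gives $\omega^{(n-1)/n}\le C\omega'$, and hence $\omega(r/2)=0$.

The upper bound in (b) and the compactness in (d) follow from the usual cut-and-paste comparisons. Where only two phases occur, each is an almost minimizer of perimeter. So (a) reduces the rest of (b) and (d) to the density estimates and the $C^{1,\gamma}$ regularity theorem of \cite[Chapters 21 and 26]{Maggi}. Part (c) is the monotonicity formula for rectifiable varifolds with bounded mean curvature \cite[\S17]{Simon}.
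\end{proof}

Parts (b) and (d) and a compactness argument give $\theta>0$ such that, in the setting of the lemma,
\begin{equation}\label{sharp porous}
\begin{gathered}
\text{if }x\in\pa E,\text{ there is }y\in\pa E\cap B_{r/2}(x)\text{ such that}\\
\text{all points of }\pa E\cap B_{\theta r}(y)\text{ are }\theta r\text{-regular.}
\end{gathered}
\end{equation}

\subsection{Sharp interface limit}
The next statement is the standard consequence of $\Gamma$-convergence \cite{Baldo,Gaz} and of the density estimates of Alikakos and Fusco \cite{AF}; see also \cite[Chapter 5]{AFS}.

\begin{lemma}\label{lem:compact}
Let $u_k$ be minimizers in $B_{r_k}(x_k)$, with $r_k\to\infty$. Along a subsequence, $u_k(x_k+r_k\,\cdot)$ converges to a minimizing partition $E$ of $B_1$, in $L^1(B_1)$ and locally uniformly in $B_1\setminus\pa E$. Moreover, $r_k\,e(u_k)(x_k+r_kx)\,dx\rightharpoonup\mu_E$ in $B_1$.
\end{lemma}

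\section{Minimizers on large balls and the monotonicity formula}\label{sec:balls}

We begin with the usual covering estimate for porous sets.

\begin{lemma}\label{lem:cover}
Let $\mu$ be a Radon measure, $0<\ell\le R$, $\theta\in(0,1)$, and let $S$ be contained in a ball of radius $4R$. Suppose that for all $x\in S$ and $r\in[\ell,R]$ we have $\mu(B_{3r}(x))\le C_0r^{n-1}$, and there is a ball
\[
B_{2\rho}(y)\subset B_r(x)\setminus S\qquad\text{with}\quad\rho\ge\theta r,\quad\mu(B_\rho(y))\ge\theta r^{n-1}.
\]
Then $S$ is covered by $C(R/\ell)^{n-1-\beta}$ balls of radius $2\ell$ centered on $S$. Here $C$ and $\beta\in(0,1)$ depend only on $n,\theta,C_0$.
\end{lemma}

\begin{proof}
Let $\omega(r)=\mu(N_r(S))$, and let $K(r)$ be the cardinality of a maximal $2r$-separated subset of $S$. The balls $B_\rho(y)$ attached to its points are disjoint and lie in $N_r(S)\setminus N_{\theta r}(S)$. Hence
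\[
\theta K(r)r^{n-1}\le\omega(r)-\omega(\theta r),\qquad\omega(r)\le C_0K(r)r^{n-1}.
\]
So $\omega(\theta r)\le(1-\theta/C_0)\omega(r)$ for $r\in[\ell,R]$. Since $K(R)\le C$, iteration gives $\omega(\ell)\le C(\ell/R)^\beta R^{n-1}$. The first inequality then bounds $K(\ell)$.
\end{proof}

Next we identify the phases that are present near a point of $Z$.

\begin{lemma}\label{lem:phases}
There are $L_0,r_0,\eta_1,\theta>0$ such that the sets
\[
\Omega_k=\{y:|u-a_k|<\delta\text{ on }B_{L_0}(y)\}
\]
have the following properties whenever $u$ is a minimizer in $B_r(x)$ and $r\ge r_0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\int_{B_r(x)}\dist(u,\{a_i,a_j\})\le\eta_1r^n$, then $B_{r/4}(x)\cap\Omega_k=\emptyset$ for $k\ne i,j$.
\item If $x\in Z$, there is a ball $B_{3\rho}(y)\subset B_r(x)$ that meets exactly two of the sets $\Omega_k$, with $\rho\ge\theta r$ and $J(u;B_\rho(y))\ge\theta r^{n-1}$.
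\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\eta_1<\delta\min\{\eta_0,|B_1|\}$. Call a ball \emph{good} if it satisfies the integral bound in (i). Along any sequence of good balls with radii tending to infinity, the limit in Lemma \ref{lem:compact} has only the phases $a_i,a_j$ in $B_{1/2}$, by Lemma \ref{lem:sharp}(a). So there is $L_0$ with this property: if $B_r(x)$ is good and $r\ge L_0$, then $B_{r/4}(y)$ is good for every $y\in B_{r/4}(x)$. Iterating, each such $y$ is the center of a good ball of radius less than $L_0$. Since $\eta_1<\delta|B_1|$, this is impossible if $y\in\Omega_k$ with $k\ne i,j$. This proves (i).

If (ii) fails, take counterexamples with $\theta\to0$ and $r\to\infty$, and let $E$ be their limit. Uniform convergence off $\pa E$ forces $0\in\pa E$. So there are a regular point $y$ and a ball $B_{12\rho}(y)\subset B_1$ in which $E$ has just two phases $a_i,a_j$. Far along the sequence, the ball corresponding to $B_{3\rho}(y)$ meets $\Omega_i$ and $\Omega_j$ by uniform convergence, and meets no other $\Omega_k$ by (i). The energy bound follows from $\mu_E(B_\rho(y))>0$. This is a contradiction.
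\end{proof}

In the next two propositions, $u$ is a minimizer in $B_{8R}$, $R$ is larger than a fixed constant, and
\[
\ell=R^{1/2},\qquad h=R^{3/4},\qquad I=(R^{-1},1-R^{-1}).
\]
The exponent $\alpha\in(0,\frac14]$ will be decreased finitely many times.

\begin{proposition}[Lower bound]\label{prop:lower}
There are partitions $E^t$ of $B_{3R}$, defined for a.e.\ $t\in I$, such that
\begin{equation}\label{L1 close}
\int_{B_{3R}}|u-E^t|\,dx\le C_1R^{n-1/2}
\end{equation}
and, for every Borel set $A\subset B_{3R}$,
\begin{equation}\label{lower}
\fint_I\mu_{E^t}(A)\,dt\le\int_A\sqrt{2W(u)}\,|\nabla u|\,dx+CR^{n-1-\alpha}.
\end{equation}
\end{proposition}

\begin{proof}
Consider the closed cubes $Q$ of a grid of side $\ell$ that meet $B_{3R}$. Let $Q^*$ be the concentric cube of side $3\ell$ and set $P(Q)=\{k:\Omega_k\cap Q^*\ne\emptyset\}$. If $\dist(Q,Z)<\ell/2$, then $\#P(Q)\ge2$ by Lemma \ref{lem:phases}(ii). Otherwise $Q$ lies in one $\Omega_k$. Define $E^t$ on $Q$ as follows.
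\begin{itemize}
\item If $P(Q)=\{i\}$, let $E^t=a_i$.
\item If $P(Q)=\{i,j\}$ with $i<j$, let $E^t=a_j$ where $d_W(a_i,u)>t\sigma_{ij}$, and $E^t=a_i$ elsewhere.
\item If $\#P(Q)\ge3$, call $Q$ \emph{bad} and let $E^t=a_1$.
\end{itemize}

We first count the bad cubes. Let $S$ be the set of $x\in Z\cap B_{4R}$ for which $B_{4\sqrt n\ell}(x)$ meets at least three of the $\Omega_k$. If $Q$ is bad, the connected set $Q^*$ contains a point of $Z$, and this point belongs to $S$. By Lemma \ref{lem:phases}(ii) and \eqref{basic}, Lemma \ref{lem:cover} applies to $S$ and $\mu=e(u)\,dx$ on the scales $4\sqrt n\ell/\theta\le r\le R$. So there are at most $C(R/\ell)^{n-1-\beta}$ bad cubes. Their boundaries have total area at most $CR^{n-1-\beta/2}$.

Now let $F$ be a common face of two cubes $Q,Q'$ that are not bad. If some $z\in Z$ has $\dist(z,F)<\ell/2$, then $B_{\ell/2}(z)\subset Q^*\cap Q'^*$ meets two of the $\Omega_k$. Thus $P(Q)=P(Q')$, and $E^t$ is given by the same formula on both cubes. If there is no such $z$, then by \eqref{decay} there is $k\in P(Q)\cap P(Q')$ with $d_W(a_k,u)\le Ce^{-c\ell}$ near $F$. For $t\in I$, both definitions then give $E^t=a_k$ near $F$.

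Let $O_{ij}$ be the interior of the union of the cubes with $P(Q)=\{i,j\}$. We have shown that
\[
\mu_{E^t}(A)\le\sum_{i<j}\sigma_{ij}\Per\big(\{d_W(a_i,u)>t\sigma_{ij}\};A\cap O_{ij}\big)+CR^{n-1-\beta/2}.
\]
The coarea formula, $|I|=1-2/R$ and \eqref{basic} give \eqref{lower}.

Outside $N_{C\ell}(Z)$ we have $|u-E^t|\le Ce^{-c\ell}$. By Lemma \ref{lem:phases}(ii), each ball of radius $\ell$ centered on $Z\cap B_{4R}$ carries energy at least $\theta\ell^{n-1}$. Hence $|N_{C\ell}(Z)\cap B_{3R}|\le C\ell R^{n-1}$, and \eqref{L1 close} follows.
\end{proof}

\begin{proposition}[Upper bound]\label{prop:upper}
Let $\rho\in[R,2R]$, and let $F$ be any partition of $B_{\rho+h}$ with $\int_{A_{\rho,\rho+h}}|u-F|\le C_1R^{n-1/2}$. Then
\[
J(u;B_\rho)\le\mu_F(B_{\rho+h})+CR^{n-1-\alpha}.
\]
\end{proposition}

\begin{proof}
By \eqref{basic} we may assume $\mu_F(B_{\rho+h})\le CR^{n-1}$. Let $G$ minimize $\mu_G(B_{\rho+h})+\ell^{-1}|\{G\ne F\}|$ among all partitions of $B_{\rho+h}$. Then $G$ is an $\ell^{-1}$-minimizer. With $\mu=\mu_G$,
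\begin{equation}\label{G}
\mu(B_{\rho+h})\le\mu_F(B_{\rho+h}),\qquad|\{G\ne F\}|\le CR^{n-1/2}.
\end{equation}
We take each phase $G_k$ to be open, namely a union of components of the complement of $\pa G$. Put $B=B_{\rho+h-\ell}$.

\emph{Step 1. The irregular part of $\pa G$.} Let $S$ be the set of points of $\pa G\cap B_{\rho+h-\ell/2}$ that are not $\ell^{1/2}$-regular. Fix a small $c_1>0$. By \eqref{sharp porous} and Lemma \ref{lem:sharp}(b), for $x\in S$ we may apply Lemma \ref{lem:cover} to $S\cap B_{c_1\ell}(x)$ on the scales $C\ell^{1/2}\le r\le c_1\ell$. This gives
\[
\mu(S\cap B_{c_1\ell}(x))\le C\ell^{n-1-\beta/2}\le C\ell^{-\beta/2}\mu(B_{c_1\ell/2}(x)).
\]
Summing over a maximal $c_1\ell$-separated subset of $S$, we obtain
\begin{equation}\label{irregular}
\mu(S)\le C\ell^{-\beta/2}R^{n-1}.
\end{equation}

\emph{Step 2. A diffuse version of $G$.} Let $T=\ell^{\beta/32}$ and $d_k=\min\{\dist(\cdot,G_k),2T\}$. Say that a pair $i\ne j$ is \emph{admissible at $x$} if $d_k(x)\ge T$ for all $k\ne i,j$. By \eqref{profile}, the value
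\[
v(x)=U^T_{ij}\big(d_i(x)-d_j(x)\big)
\]
does not depend on the admissible pair. We use this formula on the set $X$ of those $x\in B$ for which $d_k(x)<2T$ for at most two indices. If $x,x'\in X$ and $|x-x'|\le T$, one pair is admissible at both points. So $v$ is $C$-Lipschitz on $X$, and we extend it to $B$ with $|v|+|\nabla v|\le C$. Outside $N_{2T}(\pa G)$ we have $v=G$. By Lemma \ref{lem:sharp}(b),
\begin{equation}\label{vG}
\int_B|v-G|\le CTR^{n-1}.
\end{equation}

By Fubini's theorem,
\[
J(v;B)=\int j(y)\,d\mu(y),\qquad j(y):=\int_{B\cap B_{3T}(y)}\frac{e(v)(x)}{\mu(B_{3T}(x))}\,dx.
\]
The denominator is at least $cT^{n-1}$ on $N_{2T}(\pa G)$, so $j\le CT$.

Suppose $y$ is $\ell^{1/2}$-regular, and use the coordinates in the definition. In $B_{7T}$ the interface is a graph of slope at most $\omega=(7T\ell^{-1/2})^{1/4}$. It separates a phase $a_i$ below from a phase $a_k$ above. In $B\cap B_{3T}$ we have $v=U^T_{ik}(d)$, where the signed distance $d$ satisfies $|d-x_n|\le CT\omega$. Therefore
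\[
e(v)(x)\le e(U^T_{ik})(x_n)+CT\omega,
\]
and $e(v)(x)=0$ unless $|x_n|\le2T$. For such $x$, projection onto $\{x_n=0\}$ gives
\[
\mu(B_{3T}(x))\ge(1-C\omega)\,\sigma_{ik}\,\cH^{n-1}\big(\{z\in B_{3T}:z_n=x_n\}\big).
\]
Integrating over horizontal slices, we find
\[
j(y)\le\frac{1+C\omega}{\sigma_{ik}}\int_{-2T}^{2T}\big(e(U^T_{ik})+CT\omega\big)\,dt\le1+Ce^{-cT}+CT^2\omega.
\]
Here $T^2\omega\le C\ell^{-7/128}$, because $\beta<1$. Together with \eqref{G} and \eqref{irregular}, this yields
\begin{equation}\label{Jv}
J(v;B)\le\mu_F(B_{\rho+h})+CR^{n-1-\alpha}.
\end{equation}

\emph{Step 3. Gluing.} By \eqref{G}, \eqref{vG} and the hypothesis, the integral of $e(u)+e(v)+|u-v|^2$ over $A_{\rho,\rho+h-\ell}$ is at most $CR^{n-1/2}$. So on some shell $A_{r,r+1}\subset A_{\rho,\rho+h-\ell}$ it is at most $CR^{n-1/2}/h=CR^{n-5/4}$. Let $w$ equal $v$ in $B_r$ and interpolate linearly in $|x|$ from $v$ to $u$ across this shell. In the shell, $W(w)\le C(W(u)+|u-v|^2)$. By minimality,
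\[
J(u;B_\rho)\le J(w;B_{r+1})\le J(v;B)+CR^{n-5/4}.
\]
Now use \eqref{Jv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mono}]
By \eqref{basic}, it suffices to prove \eqref{equip} for large $R$. Choose $\rho\in[R,2R]$ with $J(u;A_{\rho,\rho+h})\le ChR^{n-2}$. Apply Proposition \ref{prop:upper} to $F=E^t$ and average in $t$. By \eqref{lower},
\[
\frac12\int_{B_\rho}\big(|\nabla u|-\sqrt{2W(u)}\big)^2=J(u;B_\rho)-\int_{B_\rho}\sqrt{2W(u)}\,|\nabla u|\le CR^{n-1-\alpha}.
\]
The Cauchy-Schwarz inequality gives \eqref{equip} with exponent $\alpha/2$, which we rename $\alpha$.

The stress tensor
\begin{equation}\label{stress}
\mathsf T_{kl}=e(u)\delta_{kl}-\pa_ku\cdot\pa_lu
\end{equation}
is divergence free. Testing it against $x$ in $B_r$ gives the Pohozaev identity
\[
\Theta'(r)=r^{1-n}\int_{\pa B_r}|\pa_ru|^2+r^{-n}\int_{B_r}\big(W(u)-\tfrac12|\nabla u|^2\big).
\]
The last term is $O(r^{-1-\alpha})$ by \eqref{equip}. Integration gives \eqref{mono}.

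Let $u$ be entire. Since $\Theta$ is bounded, \eqref{mono} shows that $\Theta_\infty$ exists and that
\begin{equation}\label{radial finite}
\int_{\BR^n\setminus B_1}|x|^{1-n}|\pa_ru|^2\,dx<\infty.
\end{equation}
Put $f_r(x)=\big(d_W(a_i,u(rx))\big)_{i=1}^N$. Differentiate in $r$, and use $|\pa_rd_W(a_i,u)|\le\sqrt{2W(u)}|\pa_ru|$, the Cauchy-Schwarz inequality and \eqref{basic}. For $r,r'\in[R,2R]$ we obtain
\begin{equation}\label{drift}
\|f_r-f_{r'}\|_{L^1(A_{1/2,1})}\le C\Big(\int_{A_{R/2,2R}}|x|^{1-n}|\pa_ru|^2\,dx\Big)^{1/2}.
\end{equation}
The right side tends to $0$ as $R\to\infty$. Hence every limit provided by Lemma \ref{lem:compact} is $0$-homogeneous. Convergence of the energy measures gives $\mu_E(B_1)=\Theta_\infty$.
\end{proof}

\section{Traces on the sphere and the epiperimetric inequality}\label{sec:epi}

In this section $n=3$. For a partition $\Sigma$ of $\BS^2$, let $L(\Sigma)$ be its weighted length, and let $\widehat\Sigma(x)=\Sigma(x/|x|)$. Define
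\[
\fm(\Sigma)=\inf\big\{\mu_F(\overline{B_1}):F=\widehat\Sigma\text{ outside }B_1\big\},\qquad\cG(\Sigma)=\tfrac12L(\Sigma)-\fm(\Sigma).
\]
Since $\mu_{\widehat\Sigma}(\overline{B_1})=L(\Sigma)/2$, the \emph{gain} $\cG(\Sigma)$ is nonnegative.

For a partition $F$ in $\BR^3$, write $F_r=F(r\,\cdot)|_{\BS^2}$. Let $\nu^T$ be the component of the unit normal to the interface that is orthogonal to $x$. The coarea formula gives, for Borel $\varphi\ge0$,
\begin{equation}\label{slice}
\int\varphi(|x|)\,|\nu^T|\,d\mu_F=\int\varphi(r)\,r\,L(F_r)\,dr.
\end{equation}

\begin{proposition}[Epiperimetric inequality]\label{prop:epi}
For every $L_*\ge0$ there are $c_0,\gamma\in(0,1)$, depending only on $L_*$ and $(\sigma_{ij})$, such that every partition $\Sigma$ of $\BS^2$ with $|L(\Sigma)-L_*|\le c_0$ satisfies
\[
\cG(\Sigma)\ge c_0\,|L(\Sigma)-L_*|^{1+\gamma}.
\]
\end{proposition}

No closeness of $\Sigma$ to a given link is required. The proof is based on three lemmas.

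\begin{lemma}[Reduction to a finite network]\label{lem:network}
For every $\Sigma$ there is $\Sigma'$ with $L(\Sigma')\le L(\Sigma)$ and
\[
\cG(\Sigma)\ge\cG(\Sigma')+\tfrac14\big(L(\Sigma)-L(\Sigma')\big),
\]
whose interface has the following structure. It consists of at most $C$ arcs of class $C^{1,1}$, with curvature at most $C$, that meet only at endpoints. Its length in any ball of radius $r$ is at most $Cr$.
\end{lemma}

\begin{proof}
Let $\bar\sigma=\max\sigma_{ij}$, and let $\Sigma'$ minimize $L(\Sigma')+4\bar\sigma\cH^2(\{\Sigma'\ne\Sigma\})$. A competitor for $\fm(\Sigma')$ becomes a competitor for $\fm(\Sigma)$ if we allow a jump across $\BS^2$. So
\[
\fm(\Sigma)\le\fm(\Sigma')+\bar\sigma\cH^2(\{\Sigma'\ne\Sigma\})\le\fm(\Sigma')+\tfrac14\big(L(\Sigma)-L(\Sigma')\big),
\]
which is the stated inequality.

For every $\Pi$ we have $L(\Sigma')\le L(\Pi)+4\bar\sigma\cH^2(\{\Pi\ne\Sigma'\})$. Apply this to the slices of a competitor and use \eqref{slice}. It follows that $E=\widehat{\Sigma'}$ is an $8\bar\sigma$-minimizer in $\BR^3\setminus\overline{B_{1/2}}$. Lemma \ref{lem:sharp}(b) gives the length bound. Let $S$ be the set of points of $\pa E\cap\BS^2$ that are not regular.

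We claim that there are $\eta,r_1>0$, independent of $\Sigma$, such that
\begin{equation}\label{drop}
x,y\in S,\quad0<r=|x-y|\le r_1\quad\Longrightarrow\quad\vartheta_E(x,2r)-\vartheta_E(x,r/2)\ge\eta.
\end{equation}
Otherwise take counterexamples $E^k,x_k,y_k$ with $\eta\to0$ and $r_k\to0$. Along a subsequence, $x_k\to x_\infty$, the vectors $(y_k-x_k)/r_k$ converge to a unit vector $y\perp x_\infty$, and $E^k(x_k+r_k\,\cdot)$ converges to a minimizing partition $E^\infty$ of $\BR^3$ with $y\in\pa E^\infty$. Since the $E^k$ are cones, $E^\infty$ is invariant under translations along $x_\infty$. By Lemma \ref{lem:sharp}(c), it is $0$-homogeneous in $A_{1/2,2}$. Near $y$ it is therefore a step function of the angle around the axis $\BR x_\infty$, so $y$ is regular. By Lemma \ref{lem:sharp}(d), $y_k$ is regular for large $k$. This contradiction proves \eqref{drop}.

We now count scales, as in \cite{CN}. Any subset of $\BR^3$ of diameter $d$ splits into at most $C_2$ sets of diameter at most $d/8$. So if $\#S>C\,C_2^{J}$, there are sets $S\supset S_0\supset\dots\supset S_J$, each with at least two points, such that $\diam S_0\le r_1$ and $\diam S_{j+1}\le\frac18\diam S_j$. Fix $x\in S_J$ and choose $y_j\in S_j$ with $\rho_j=|x-y_j|\ge\frac12\diam S_j$; the sets may be taken finite. The intervals $(\rho_j/2,2\rho_j)$ are disjoint. By \eqref{drop} and Lemma \ref{lem:sharp}(b),(c), we get $J\eta\le C$. Hence $\#S\le C$.

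Away from $S$, the interface of $\Sigma'$ is an embedded $C^1$ curve. Its first variation shows that it is $C^{1,1}$ with curvature at most $C$. Closed components have length at least $c$, so their number is bounded. Each other component has finite length and both ends in $S$. The length bound in small balls limits the number of ends at each point of $S$. This gives the stated structure.
\end{proof}

\begin{lemma}[Straightening]\label{lem:straight}
There is an integer $K$, depending only on $(\sigma_{ij})$, with the following property. For $\Sigma'$ as in Lemma \ref{lem:network} there is $\Sigma''$, whose interface lies in a union of $K$ great circles, with $L(\Sigma'')\le L(\Sigma')$ and
\[
\cG(\Sigma')\ge\tfrac14\cG(\Sigma'')+\tfrac1{16}\big(L(\Sigma')-L(\Sigma'')\big).
\]
\end{lemma}

\begin{proof}
Identify $\BS^2$ with the surface of a circumscribed cube by central projection. On each face, great circles become straight lines. Divide the faces into squares of a small side $w_0$. By Poincar\'e's integral-geometric formula, we can rotate the cube so that the network meets the edges of the squares in at most $C(w_0)$ points. Cut the arcs at these points.

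In a square $Q$ there are at most $C(w_0)$ arcs. Their total length, and hence their total curvature, is at most $Cw_0$. Fix $w_0$ so that the total curvature is less than $1$. The tangent directions then fill boundedly many intervals of $\BR/\pi\mathbb Z$, of total length less than $1$. So some direction makes an angle at least $c$ with all tangents. We call it vertical. All arcs in $Q$ are now graphs with slope at most $C$.

Draw vertical lines through all endpoints, and add further ones so that consecutive lines are at most $w$ apart. The small constant $w$ is fixed below, and $c,C$ do not depend on it. Between two consecutive lines, the network consists of graphs $g_1<\dots<g_k$ over a common open interval. Let $\bar g_j$ be the affine function with the same end values as $g_j$, and set $g_j^t=(1-t)g_j+t\bar g_j$. For $t<1$ these graphs remain strictly ordered and inside $Q$, and their endpoints do not move. Keeping the labels of the regions between them, we obtain partitions $\Sigma^t$ of $\BS^2$. Let $\Sigma''$ be their limit as $t\to1$. Its interface lies in at most $K=K(w)$ great circles.

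The spherical length of a graph is $l(g)=\int\mathcal L(x,g,g')\,dx$, where $\mathcal L$ is smooth and uniformly convex in $g'$ for bounded slopes. For small $w$, the Poincar\'e inequality gives
\[
\frac{d^2}{dt^2}\,l(g_j^t)\ge c\int|(g_j-\bar g_j)'|^2\ge\frac c{w^2}\int|g_j-\bar g_j|^2.
\]
The first derivative vanishes at $t=1$, because $\bar g_j$ is a geodesic. Hence $L(\Sigma^t)\le L(\Sigma')$. By lower semicontinuity at $t=1$,
\[
d:=L(\Sigma')-L(\Sigma'')\ge\frac c{w^2}\sum\int|g_j-\bar g_j|^2,
\]
where the sum is over all graphs in all squares.

Define $F$ on $A_{1/2,1}$ by $F_r=\Sigma^{2-2r}$. The interfaces of $F_r$ move with normal speed at most $C|g_j-\bar g_j|$. So $|\nu^T|^{-1}\le1+C|g_j-\bar g_j|^2$, and
\[
\mu_F(A_{1/2,1})\le\tfrac38L(\Sigma')+Cw^2d.
\]
In $B_{1/2}$ use rescaled competitors for $\fm(\Sigma'')$. Then $\fm(\Sigma')\le\frac38L(\Sigma')+Cw^2d+\frac14\fm(\Sigma'')$, that is,
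\[
\cG(\Sigma')\ge\tfrac14\cG(\Sigma'')+\big(\tfrac18-Cw^2\big)d.
\]
Choose $w$ with $Cw^2\le\frac1{16}$.
\end{proof}

For the last lemma we need two classical results. By the uniformization theorem, a compact subanalytic set is the image of a compact real-analytic manifold without boundary under a real-analytic map \cite[Theorem 0.1]{BM}. By \L ojasiewicz's gradient inequality \cite[Section 6]{BM} and compactness, if $f$ is analytic on such a manifold and $L_*\in\BR$, there is $\gamma\in(0,1)$ such that
\begin{equation}\label{Loj}
|\nabla f|^2\ge c\,|f-L_*|^{1+\gamma}\qquad\text{wherever }|f-L_*|\text{ is sufficiently small.}
\end{equation}
The gradient is taken in any fixed smooth Riemannian metric.

\begin{lemma}[Polygonal traces]\label{lem:poly}
Proposition \ref{prop:epi} holds for the partitions whose interface lies in a union of $K$ great circles.
\end{lemma}

\begin{proof}
The cells cut out by the circles are connected. So such a partition has the form
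\[
\Sigma_\omega(x)=\chi\big(\sgn(\omega_1\cdot x),\dots,\sgn(\omega_K\cdot x)\big),\qquad\omega\in(\BS^2)^K,
\]
for one of the finitely many maps $\chi:\{\pm1\}^K\to\cA$. Fix $\chi$. The formula defines a partition for \emph{every} $\omega$, and $\Sigma_\omega$ depends continuously on $\omega$ in $L^1$. Thus $\omega\mapsto L(\Sigma_\omega)$ is bounded and lower semicontinuous.

Split $(\BS^2)^K$ into finitely many semialgebraic sets according to the combinatorics of the arrangement. On each of them, $L(\Sigma_\omega)$ is a finite sum of terms $\sigma_{ij}\arccos b(\omega)$ with $b$ semialgebraic. The function $\arccos$ is the inverse of $\cos|_{[0,\pi]}$, so it is globally subanalytic. This class of functions is closed under sums and compositions \cite{DM}. The closure of the graph of $\omega\mapsto L(\Sigma_\omega)$ is therefore a compact subanalytic set. Let
\[
(\omega,f):\mathcal M\to(\BS^2)^K\times\BR
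\]
be a uniformization of it. By lower semicontinuity,
\[
L(\Sigma_{\omega(z)})\le f(z)\qquad\text{for all }z\in\mathcal M.
\]
A given partition of our family can be written as $\Sigma=\Sigma_{\omega(z_0)}$ with $L(\Sigma)=f(z_0)$.

Let $b=|\nabla f(z_0)|$ and $z(t)=\exp_{z_0}(-t\tau\nabla f(z_0))$ for $t\in[0,1]$. If $\tau>0$ is small, depending only on $\mathcal M$ and $f$, then $f(z(t))\le f(z_0)-t\tau b^2/2$. Define $F$ in $B_1$ by $F_r=\Sigma_{\omega(z(1-r))}$. Its interface lies in the $K$ surfaces $\{x:\omega_k(z(1-|x|))\cdot x=0\}$. On such a surface, the gradient of the defining function has tangential part $\omega_k$, of length one, and radial part of size at most $C\tau b$. So $|\nu^T|^{-1}\le1+C\tau^2b^2$. By \eqref{slice},
\[
\fm(\Sigma)\le(1+C\tau^2b^2)\int_0^1r\Big(f(z_0)-\frac{(1-r)\tau b^2}2\Big)dr\le\frac{L(\Sigma)}2-\Big(\frac\tau{12}-C\tau^2\Big)b^2.
\]
Fix $\tau$ small and apply \eqref{Loj}.
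\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:epi}]
Lemmas \ref{lem:network} and \ref{lem:straight} give $\cG(\Sigma)\ge\frac14\cG(\Sigma'')+\frac1{16}d$, where $d=L(\Sigma)-L(\Sigma'')\ge0$. Let $b=|L(\Sigma)-L_*|$. If $d\ge b/2$, we are done. Otherwise $b/2\le|L(\Sigma'')-L_*|\le3b/2$, and Lemma \ref{lem:poly} applies to $\Sigma''$ when $b$ is small.
\end{proof}

\section{Proof of Theorem \ref{thm:unique}}\label{sec:unique}

From now on, constants may also depend on $u$.

\subsection{Uniqueness of the cone}
A planar minimizer, extended constantly in a third variable, is a minimizer in $\BR^3$ by Fubini's theorem. So we may assume $n=3$. Let $c_0,\gamma$ be given by Proposition \ref{prop:epi} for $L_*=2\Theta_\infty$. Take $R$ so large that $|\Theta-\Theta_\infty|\le c_0/4$ on $[R,\infty)$, and let $E^t$ be as in Proposition \ref{prop:lower}. Denote by $\langle\cdot\rangle$ the average over $(t,\rho)\in I\times(R,2R)$ with respect to $dt\,d\rho/\rho$.

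For a.e.\ $(t,\rho)$, the slice $E^t_\rho$ has finite length and equals the trace of $E^t$ on $\pa B_\rho$. Apply Proposition \ref{prop:upper} to the partitions that equal $E^t$ outside $B_\rho$ and a rescaled competitor for $\fm(E^t_\rho)$ inside. This gives
\[
\Theta(\rho)\le\fm(E^t_\rho)+\eta,\qquad\eta(t,\rho):=\rho^{-2}\mu_{E^t}(A_{\rho,\rho+h})+CR^{-\alpha}.
\]
By Fubini's theorem and \eqref{lower}, $\langle\eta\rangle\le CR^{-\alpha}$. Set
\[
\zeta(t,\rho)=\tfrac12L(E^t_\rho)-\Theta(\rho)+2\eta.
\]
Then $\zeta\ge\cG(E^t_\rho)+\eta$. In particular $|\frac12L(E^t_\rho)-\Theta(\rho)|\le\zeta$.

We claim that
\begin{equation}\label{pointwise}
|\Theta(\rho)-\Theta_\infty|\le C\zeta(t,\rho)^{1/(1+\gamma)}.
\end{equation}
This is clear if $\zeta\ge c_0/4$. Otherwise $|L(E^t_\rho)-L_*|\le c_0$. Proposition \ref{prop:epi} then gives $c_0|L(E^t_\rho)-L_*|^{1+\gamma}\le\zeta$, and \eqref{pointwise} follows.

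By \eqref{slice}, and by \eqref{lower} applied to the superlevel sets of $|x|^{-2}\mathbf 1_{A_{R,2R}}$,
\begin{align*}
\fint_I\int_R^{2R}L(E^t_\rho)\,\frac{d\rho}\rho\,dt&\le\int_{A_{R,2R}}\frac{e(u)}{|x|^2}\,dx+CR^{-\alpha}\\
&=\Theta(2R)-\Theta(R)+2\int_R^{2R}\Theta\,\frac{d\rho}\rho+CR^{-\alpha}.
\end{align*}
Consequently
\begin{equation}\label{zeta}
(2\log2)\,\langle\zeta\rangle\le\Theta(2R)-\Theta(R)+CR^{-\alpha}.
\end{equation}

Put $b_k=\Theta_\infty-\Theta(2^k)+C_32^{-\alpha k}$ and $\Delta_k=b_k-b_{k+1}$. If $C_3$ is large, \eqref{mono} gives
\begin{equation}\label{Delta}
\Delta_k\ge2^{-\alpha k}+\int_{A_{2^k,2^{k+1}}}|x|^{-2}|\pa_ru|^2\,dx.
\end{equation}
Thus $b_k$ decreases to $0$. Take $R=2^k$. By \eqref{mono} and \eqref{Delta}, $|\Theta(\rho)-\Theta(R)|\le C\Delta_k$ for $\rho\in[R,2R]$. By \eqref{zeta}, $\langle\zeta\rangle\le C\Delta_k$. Averaging \eqref{pointwise} and using Jensen's inequality, we get for large $k$
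\[
b_k^{1+\gamma}\le C(b_k-b_{k+1}).
\]
This implies $b_{k+1}^{-\gamma}-b_k^{-\gamma}\ge c$, so $b_k\le Ck^{-1/\gamma}$. It also implies
\[
\sum_{k\ge j}\Delta_k^{1/2}\le C\sum_{k\ge j}\frac{b_k-b_{k+1}}{b_k^{(1+\gamma)/2}}\le Cb_j^{(1-\gamma)/2}\le Cj^{-\frac{1-\gamma}{2\gamma}}.
\]

By \eqref{drift} and \eqref{Delta}, the maps $f_R$ converge in $L^1(A_{1/2,1})$ at the rate $(\log R)^{-(1-\gamma)/(2\gamma)}$. If $E$ is any blow-down cone, the limit is $(d_W(a_i,E))_i$. Hence $E$ is unique. Since $|u-a_i|^2\le Cd_W(a_i,u)$, summation over dyadic annuli gives \eqref{rate}.

The link $\Sigma$ of a minimizing cone has $\cG(\Sigma)=0$ and $L(\Sigma)\le C$. By Proposition \ref{prop:epi}, the lengths of such links have no accumulation point. So $\Theta_\infty$ takes only finitely many values.

\subsection{Localization of the diffuse interface in the plane}
Let $n=2$ and let $u$ be nonconstant. Then $Z\ne\emptyset$ by \eqref{decay}, so $0\in\pa E$ by Lemma \ref{lem:compact}. Since $E$ is a cone of locally finite perimeter, $\pa E$ is a finite union of rays. By \eqref{decay}, it suffices to prove that $\dist(\cdot,\pa E)$ is bounded on $Z$.

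The tensor \eqref{stress} is symmetric and divergence free. So there is $\psi\in C^2(\BR^2)$ with $\psi_{yy}=\mathsf T_{11}$, $\psi_{xx}=\mathsf T_{22}$ and $\psi_{xy}=-\mathsf T_{12}$. Thus
\begin{equation}\label{Airy}
\Delta\psi=2W(u),\qquad|D^2\psi|\le Ce(u)\le Ce^{-c\dist(\cdot,Z)}.
\end{equation}
Let $D$ be a sector of $E$. In each strictly smaller closed sector, $\dist(z,Z)\ge c|z|$ for large $|z|$. Hence there is an affine function $l_D$ such that $\psi-l_D$ and its gradient decay exponentially in all these smaller sectors.

The fields $\nabla\psi(R\,\cdot)$ are bounded in $BV_{\rm loc}$. They converge to the field that equals $\nabla l_D$ on each $D$. This limit is curl free, and its divergence is $\mu_E$ by \eqref{Airy}, \eqref{equip} and Lemma \ref{lem:compact}. Consider a ray $\BR_+\tau$ between sectors $D\subset E_i$ and $D'\subset E_j$, with unit normal $\nu$ pointing into $D'$. It follows that
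\begin{equation}\label{jump}
l_{D'}(z)-l_D(z)=\sigma_{ij}\,\nu\cdot z+\text{const}.
\end{equation}

The directions of the points of $Z$ approach the directions of the rays as $|z|\to\infty$. We consider those $z\in Z$ whose direction is near $\tau$, with $|z|$ large. Fix a small $c_1>0$. By Lemma \ref{lem:phases}(i), $B_{c_1|z|}(z)$ meets no $\Omega_k$ with $k\ne i,j$.

We claim that there is $L_1$, independent of $z$, such that for every $\rho\in[L_1,c_1|z|]$ some unit vector $\nu_\rho$ satisfies
\begin{equation}\label{flat}
\begin{aligned}
|u-a_j|<\delta&\quad\text{on }\{w\in B_{2\rho}(z):(w-z)\cdot\nu_\rho>\rho/10\},\\
|u-a_i|<\delta&\quad\text{on }\{w\in B_{2\rho}(z):(w-z)\cdot\nu_\rho<-\rho/10\}.
\end{aligned}
\end{equation}
To see this, consider any sequence with $\rho\to\infty$. If $\rho/|z|$ stays away from $0$, then \eqref{flat} eventually holds with $\nu_\rho=\nu$, by the convergence to $E$. In particular we may take $\nu_{c_1|z|}=\nu$. If $\rho/|z|\to0$, a subsequence of $u(z+\rho\,\cdot)$ converges to a minimizing partition of the plane with only the phases $a_i,a_j$, whose interface contains $0$. This interface is a line, so \eqref{flat} again holds eventually along the subsequence. The claim follows.

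Comparing \eqref{flat} at the scales $\rho$ and $\rho/2$ gives $|\nu_\rho-\nu_{\rho/2}|\le1/5$. Put $\rho_k=2^{-k}c_1|z|$ and $w_k=z+\rho_k\nu_{\rho_k}$, as long as $\rho_k\ge L_1$. By \eqref{flat}, the segment $[w_k,w_{k+1}]$ has distance at least $\rho_k/4$ from $Z$. The function
\[
P(w)=\psi(w)+\nabla\psi(w)\cdot(z-w)
\]
satisfies $|\nabla P|\le|D^2\psi|\,|z-w|$. Integrate along these segments, and then from the last $w_k$ to $z$. By \eqref{Airy},
\[
|\psi(z)-P(w_0)|\le CL_1^2+C\sum_k\rho_k^2e^{-c\rho_k}\le C.
\]
The point $w_0$ lies in a fixed smaller sector of $D'$, so $|P(w_0)-l_{D'}(z)|\le C$. Hence $|\psi(z)-l_{D'}(z)|\le C$. The same argument on the other side gives $|\psi(z)-l_D(z)|\le C$. By \eqref{jump}, $|\nu\cdot z|\le C$. This proves \eqref{planar} and completes the proof of Theorem \ref{thm:unique}.\qed

\section{Proof of Theorem \ref{thm:cross}}\label{sec:cross}

Here $n=m=2$ and $z=(x,y)$. Multiplying $W$ by a positive constant amounts to a dilation of the domain. So it is enough to obtain \eqref{tensions} up to a common factor.

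\subsection{Calibrations}
A \emph{calibration} of $W$ is a pair $(\Phi,\lambda)$, with $\Phi:\BR^2\to\BR^2$ locally Lipschitz and $\lambda:\BR^2\to[-\frac12,\frac12]$ continuous, whose \emph{defect} is nonnegative:
\begin{equation}\label{defect}
\cD(v,P):=\tfrac12|P|^2+W(v)+\lambda(v)\det P-\tr\big(D\Phi(v)P\big)\ge0
\end{equation}
for a.e.\ $v$ and all $P\in\BR^{2\times2}$. Matrix norms are Euclidean. Inequality \eqref{defect} holds at $v$ if $W\ge|D\Phi|^2$ there, and also if $\lambda=0$ and $W\ge\frac12|D\Phi|^2$ there. Testing \eqref{defect} with matrices of rank one gives
\begin{equation}\label{cal lower}
|\Phi(v)-\Phi(v')|\le d_W(v,v').
\end{equation}

The following lemma adjusts $\sigma_{13}$ without changing the calibration near a given compact set.

\begin{lemma}\label{lem:tune}
Let $W_0$ be a smooth four-well potential that satisfies \textup{(W1)} and has a calibration $(\Phi_0,\lambda_0)$. Let $K\supset\cA$ be compact and let $s_0>0$. Assume:
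\begin{enumerate}[label=\textup{(\alph*)}]
\item some smooth embedded arc from $a_1$ to $a_3$ meets $K$ in finitely many consecutive points $p_0=a_1,\dots,p_k=a_3$, and $\sum|\Phi_0(p_{l+1})-\Phi_0(p_l)|<s_0$;
\item in some neighborhood of $K$, the infimum of the $W_0$-lengths of paths from $a_1$ to $a_3$ exceeds $s_0$.
\end{enumerate}
Then there is a smooth potential $W=W_1+\Xi$, satisfying \textup{(W1)} with the same wells, such that $d_W(a_1,a_3)=s_0$. Here $\Xi\ge0$ is smooth with zero set $K$, and $W_1$ has a calibration $(\Phi,\lambda)$ with $(W_1,\Phi,\lambda)=(W_0,\Phi_0,\lambda_0)$ near $K$ and outside a compact set. If $\Phi_0\in C^1$ then $\Phi\in C^1$, and if $\lambda_0=0$ then $\lambda=0$.
\end{lemma}

\begin{proof}
Remove from the arc in (a) short pieces around the points $p_l$. Let $\Gamma$ be one of the remaining compact subarcs, with endpoints $p,p'$. Near $\Gamma$, let $\Psi(v)$ be the affine function of the arclength parameter of the nearest point on the arc that agrees with $\Phi_0$ at $p$ and $p'$. Then $\int_\Gamma|D\Psi|=|\Phi_0(p)-\Phi_0(p')|$.

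For small $\e>0$ and $j=1,2,3$, take cutoffs $\chi_j$ equal to $1$ on $N_{j\e}(\Gamma)$ and supported in $N_{(j+1)\e}(\Gamma)$, with $|\nabla\chi_j|\le C/\e$. Set $\Phi=\chi_2\Psi+(1-\chi_2)\Phi_0$ and $\lambda=(1-\chi_2)\lambda_0$. In $N_{4\e}(\Gamma)$,
\[
|D\Phi|^2\le B(v):=C\big(1+\e^{-2}|v-p|^2|v-p'|^2\big).
\]
Define
\[
W_1=\chi_1\big(\tfrac12|D\Psi|^2+\e\big)+(\chi_3-\chi_1)B+(1-\chi_3)W_0.
\]
Each of the three potentials in this convex combination satisfies \eqref{defect} where its weight is positive. So $(\Phi,\lambda)$ calibrates $W_1$. The part of the arc in $N_{4\e}(\Gamma)\setminus\Gamma$ has length $O(\e)$, and $W_1\le C$ there. Make this modification for each $\Gamma$. If the removed pieces are short and $\e$ is small, (a) gives $d_{W_1}(a_1,a_3)<s_0$.

Let $\Xi_0\ge0$ be smooth, with zero set $K$, and constant near infinity. Since $\Xi_0\le CW_1$, the distance $d_{W_1+t\Xi_0}(a_1,a_3)$ is continuous in $t\ge0$. As $t\to\infty$, paths that leave a fixed neighborhood of $K$ become arbitrarily long. By (b), the distance eventually exceeds $s_0$. Take $\Xi=t\Xi_0$ for a value $t>0$ at which it equals $s_0$.
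\end{proof}

\subsection{The potential $W^-$}
Let $\kappa=\tan\phi\in(0,1)$ and $k(p)=1-\kappa^2/3+\kappa^2p$. We use smooth global coordinates $(r,q)$ on the target plane, defined by
\[
v=\Big(2\int_0^r\sqrt{k(t^2)}\,dt,\ q\Big).
\]
Abbreviate $p=r^2$, $g=1-p$ and $k=k(p)$. On functions of $(p,q)$ we have $\pa_{v_1}=(r/\sqrt k)\,\pa_p$. Let $A(v)$ be the locally Lipschitz matrix field with columns
\[
X=\kappa|r|\big(\sqrt k\,g,\ -rq\big),\qquad Y=\big(-\sqrt k\,rq,\ g-q^2\big).
\]
The equation $\nabla u=A(u)$ reads
\begin{equation}\label{first order}
r_x=\tfrac12\kappa|r|g,\qquad r_y=-\tfrac12rq,\qquad q_x=-\kappa|r|rq,\qquad q_y=g-q^2.
\end{equation}
For a bounded solution, $|\nabla r|\le C|r|$. By Gronwall's inequality,
\begin{equation}\label{sign}
r\text{ either vanishes identically or never vanishes.}
\end{equation}

Put $\lambda_0=\kappa|r|/(3\sqrt k)\in[0,\frac13]$ and $W_0=\frac12|A|^2+\lambda_0\det A$. Since $\det A=\kappa|r|\sqrt k\,(g^2-q^2)$,
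\begin{equation}\label{W0}
2W_0=(g-q^2)^2+pq^2(1-\kappa^2+2\kappa^2p)+\kappa^2pg^2\big(k+\tfrac23\big).
\end{equation}
This function is smooth. Its zeros $a_1,a_2,a_3,a_4$ are the points $(r,q)=(1,0)$, $(0,1)$, $(-1,0)$, $(0,-1)$, and they are nondegenerate. When $p+q^2$ is large, its derivatives in $p$ and in $q^2$ are positive. So (W1) holds.

Define $\Phi_0=(\Phi^1,\Phi^2)\in C^1$ by
\[
\Phi^1=\kappa\sgn(r)\Big(\int_0^p\big(k(t)+\tfrac13\big)(1-t)\,dt-\frac{pq^2}3\Big),\qquad\Phi^2=gq-\frac{q^3}3+\frac{\kappa^2}3pgq.
\]
Differentiation gives
\[
\nabla\Phi^1=X+\lambda_0(Y_2,-Y_1),\qquad\nabla\Phi^2=Y+\lambda_0(-X_2,X_1).
\]
The right sides are the derivatives of the quadratic form $\frac12|P|^2+\lambda_0\det P$ with respect to the two columns, at $P=A$. So the defect of $(W_0,\Phi_0,\lambda_0)$ is
\begin{equation}\label{square}
\tfrac12|P-A|^2+\lambda_0\det(P-A)\ge\tfrac13|P-A|^2.
\end{equation}
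Also
\[
\Phi_0(a_1)=-\Phi_0(a_3)=\big(\tfrac23\kappa,0\big),\qquad\Phi_0(a_2)=-\Phi_0(a_4)=\big(0,\tfrac23\big).
\]

We apply Lemma \ref{lem:tune} with $K=\{|q|\le1-r^2\}$ and $s_0=\frac43$. Since $\kappa<1$, condition (a) holds for an arc that meets $K$ only at its ends. For (b), let
\[
H=\sqrt{1+\kappa^2}\,\Big(\int_p^1k(t)(1-t)\,dt+\frac{g^3}6+\frac{pq^2}2\Big).
\]
Then $|\nabla H|^2=(1+\kappa^2)\big[\frac pk\big(kg+\frac12(g^2-q^2)\big)^2+p^2q^2\big]$. Comparison with \eqref{W0} gives
\[
2W_0-|\nabla H|^2=(g^2-q^2)^2\Big(1-\frac{(1+\kappa^2)p}{4k}\Big).
\]
This is nonnegative near $K$, because $k\ge\frac23$. We have $H(a_1)=H(a_3)=0$, and $H=\frac23\sqrt{1+\kappa^2}$ on $\{r=0\}$. So every path from $a_1$ to $a_3$ near $K$ has length at least $\frac43\sqrt{1+\kappa^2}>s_0$.

Let $W^-$ be the potential given by the lemma, and let $\cD$ be the defect of $(W^-,\Phi,\lambda)$. By \eqref{square} and the properties of $\Xi$,
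\begin{gather}
\cD(v,P)=0\iff v\in K\text{ and }P=A(v),\label{zero defect}\\
\cD(v,P)\le C\big(|P-A(v)|^2+\dist(v,K)^2\big)\qquad\text{for }|v|\le M.\label{small defect}
\end{gather}

The system \eqref{first order} has explicit solutions. For $c\in[0,\infty)^4\setminus\{0\}$, let $(\pi_1,\dots,\pi_4)$ be the probability vector proportional to $(c_1e^{\kappa x},c_2e^y,c_3e^{-\kappa x},c_4e^{-y})$. Define $V_c:\BR^2\to K$ by
\[
r=\sqrt{\pi_1}-\sqrt{\pi_3},\qquad q=\pi_2-\pi_4.
\]
If $c_1c_3=0$, direct differentiation shows that $V_c$ solves \eqref{first order}. If only $c_i$ and $c_j$ are nonzero, with $\{i,j\}\ne\{1,3\}$, then $V_c$ is a one-dimensional connection with zero defect. So equality holds in \eqref{cal lower} for these pairs, and
\[
\sigma_{i,i+1}=\tfrac23\sqrt{1+\kappa^2},\qquad\sigma_{24}=\sigma_{13}=\tfrac43.
\]
The ratio of these numbers is $2\cos\phi=s$, as required.

We also need uniqueness of the connections between neighboring phases. By symmetry, consider the ray between $D_1$ and $D_2$. It has direction $\tau=(\cos\phi,\sin\phi)$ and normal $\nu=(-\sin\phi,\cos\phi)$. Let $U$ connect $a_1$ to $a_2$ with energy $\sigma_{12}$. Since $\Phi(a_2)-\Phi(a_1)=\sigma_{12}\nu$, the map $U(\nu\cdot z)$ has zero defect. By \eqref{zero defect}, $A(U)\tau=0$ and $U'=A(U)\nu$. By \eqref{sign}, $r>0$. The first component of $X+\kappa Y=0$ then gives $q=1-r^2$. By uniqueness for the ODE, $U(\nu\cdot z)$ is a translate of $V_{(1,1,0,0)}$.

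\subsection{Proof of (ii)}
Suppose that an entire minimizer $u$ for $W^-$ has $E_\phi$ as a blow-down. By Theorem \ref{thm:unique}, \eqref{planar} holds with $E=E_\phi$. Write $\cD[v;\Omega]=\int_\Omega\cD(v,\nabla v)$. For Lipschitz maps on a disk, the integrals of $\dv\Phi(v)$ and of $\lambda(v)\det\nabla v$ depend only on the boundary values; for the second one this is the degree formula. So $u$ minimizes $\cD[\,\cdot\,;B_R]$ among Lipschitz maps with its boundary values.

For $\e>0$ let $V^\e=V_{(\e,1,\e,1)}$. This map consists of two triple junctions at a distance of order $|\log\e|$. On $\{x\ge0\}$ we have $\pi_3\le\min\{\frac12,\e e^{-\kappa|x|-|y|}\}$, and $|\nabla\log\pi_i|\le C$ for all $i$. So on this half-plane, $V^\e$ and its gradient differ from those of the exact solution $V_{(\e,1,0,1)}$ by at most $C\sqrt{\pi_3}$. The other half-plane is symmetric. Hence
\begin{equation}\label{two junctions}
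\int_{\BR^2}|\nabla V^\e-A(V^\e)|^2\le C\e,
\end{equation}
with $C$ independent of $\e$. The map $V^\e$ also satisfies \eqref{planar}, with constants that depend on $\e$. Along each ray of the cross it converges to a translate of the corresponding connection.

By \eqref{radial finite}, there are $\rho_j\to\infty$ such that the integral of $|\pa_ru|^2$ over $A_{\rho_j-j,\rho_j+j}$ tends to $0$; here $\pa_r$ is again the radial derivative in the domain. Let $\tau$ be the direction of one of the four rays and $\nu$ its normal. Along a subsequence, $u(\rho_j\tau+\cdot)$ converges in $C^1_{\rm loc}$ to an entire minimizer of the form $U(\nu\cdot z)$. By \eqref{planar}, $U$ connects the two adjacent phases. By Lemma \ref{lem:compact}, its energy equals their surface tension. By the uniqueness proved above, there is $b_\tau\in\BR$ such that
\begin{equation}\label{match}
u(\rho_j\tau+\cdot)-V^\e(\rho_j\tau+b_\tau\nu+\cdot)\to0\qquad\text{in }C^1_{\rm loc}.
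\end{equation}

Choose $\xi\in C_c^\infty(\BR^2;\BR^2)$ equal to $b_\tau\nu$ near each of the four points $\tau$. Set
\[
\widetilde V_j(z)=V^\e\big(z+\xi(z/\rho_j)\big).
\]
This map takes values in $K$. The differential of the change of variables is the identity up to $O(1/\rho_j)$, and $V^\e$ has energy $O(\rho_j)$ in the region affected. By \eqref{two junctions},
\[
\int_{\BR^2}|\nabla\widetilde V_j-A(\widetilde V_j)|^2\le C\e+o(1)\qquad\text{as }j\to\infty.
\]
By \eqref{match} near the rays and exponential decay away from them, $\|u-\widetilde V_j\|_{H^1(A_{\rho_j,\rho_j+1})}\to0$. Interpolate linearly from $\widetilde V_j$ to $u$ across this annulus. Minimality and \eqref{small defect} give
\[
\cD[u;B_{\rho_j}]\le C\e+o(1).
\]
Let $j\to\infty$ and then $\e\to0$. By \eqref{zero defect}, $\nabla u=A(u)$ in $\BR^2$. But the coordinate $r$ of $u$ tends to $1$ along the positive $x$-axis and to $-1$ along the negative one. This contradicts \eqref{sign}.

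\subsection{Proof of (i)}
Choose a smooth even function $w$ with $w(t)=\frac12(1-|t|)^2$ for $|t|\ge\frac12$, $w>0$ on $(-1,1)$, and $\int_{-1}^1\sqrt{2w}=1$. Let $F(t)=\int_0^t\sqrt{2w}\,\mathbf 1_{[-1,1]}$ and $Q=[-1,1]^2$. Put
\[
a_1=-a_3=(-1,1),\quad a_2=-a_4=(1,1),\quad\nu_1=(-\sin\phi,\cos\phi),\quad\nu_2=(\sin\phi,\cos\phi).
\]
In a small neighborhood of $Q$, define $W_0(v)=w(v_1)+w(v_2)$ and
\[
\Phi_0(v)=F(v_1)\nu_1+F(v_2)\nu_2+\big(0,\ (-1-v_1)_+(-1-v_2)_+-(v_1-1)_+(v_2-1)_+\big).
\]
Then $\frac12|D\Phi_0|^2\le W_0$, with equality in $Q$ and in the outer quadrants at $a_2$ and $a_4$. Moreover,
\[
\Phi_0(a_1)=-\Phi_0(a_3)=(\sin\phi,0),\qquad\Phi_0(a_2)=-\Phi_0(a_4)=(0,\cos\phi).
\]

Join $a_2$ to $a_4$ outside $Q$ by a smooth embedded arc $\Gamma$ that follows the outward diagonals near its ends. Near the ends of $\Gamma$, in the outer quadrants, $\Phi_0$ has the form $(0,b)$ with $\nabla b$ nonzero and tangent to $\Gamma$ on $\Gamma$. Using tubular coordinates, extend $b$ smoothly to a thin neighborhood of the rest of $\Gamma$, keeping this property. There set $\Phi_0=(0,b)$ and $W_0=\frac12|\nabla b|^2$. The $W_0$-length of $\Gamma$ is $2\cos\phi=s$.

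Both $\Phi_0$ and $W_0$ are now defined near $K=Q\cup\Gamma$. Multiply $\Phi_0$ by a cutoff equal to $1$ near $K$. Replace $W_0$ by $\chi W_0+(1-\chi)(C+|v|^2)$, where $C$ is large and $\chi$ is a second such cutoff, supported where the first equals $1$. Then $W_0$ satisfies (W1) and is calibrated by $(\Phi_0,0)$.

We check the hypotheses of Lemma \ref{lem:tune} with $s_0=s$. For (a), take an arc from $a_1$ to $a_3$ outside $Q$ that crosses $\Gamma$ once, at the point where $b=0$. The sum in (a) is $2\sin\phi<s$. For (b), consider a path from $a_1$ to $a_3$ in $N_\eta(K)$, with $\eta$ small. If it stays in $N_\eta(Q)$, its length is at least $2$, since both coordinates cross $[-1,1]$. Otherwise it passes within $C\eta$ of $a_2$ or $a_4$, and by \eqref{cal lower} its length is at least $2-C\eta>s$.

Let $W^+$ be the resulting potential. By \eqref{cal lower}, the sides of $Q$ and the arc $\Gamma$ are shortest paths. So \eqref{tensions} holds.

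Let $U_0$ solve $U_0'=\sqrt{2w(U_0)}$ with $U_0(0)=0$, and put
\[
U(z)=\big(U_0(\nu_1\cdot z),\,U_0(\nu_2\cdot z)\big).
\]
This map takes values in the interior of $Q$, has blow-down $E_\phi$, and satisfies $e(U)=\dv\Phi(U)$. Since $\lambda=0$, we have $|D\Phi|\le\sqrt{2W^+}$ a.e. Mollifying $\Phi$ and passing to the limit, we find for every $V$ with $V-U\in H^1_0(B_R)$ that
\[
J(V;B_R)\ge\int_{\pa B_R}\Phi(U)\cdot\frac z{|z|}\,d\cH^1=J(U;B_R).
\]
So $U$ is an entire minimizer. This completes the proof of Theorem \ref{thm:cross}.\qed

\end{document}
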